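\documentclass{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathcal E}
\def\B{\mathcal B}
\def\cO{\mathcal O}
\def\w{\omega}
\def\z{\zeta}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Stokes constants of the topological string on toric Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The genus expansion of the Gromov--Witten potential of a Calabi--Yau threefold is in general a divergent series. It has been conjectured that, near the large radius limit, the first singularities of its Borel transform are the central charges of D2--D0 branes, and that their Stokes constants are the genus zero Gopakumar--Vafa invariants. We prove this for all smooth semi-projective toric Calabi--Yau threefolds. For the K\"ahler class $T\w$ we determine every singularity in a disc of radius $\frac12\sigma T^2-O(T\log T)$, where $\sigma$ is the least value of $\w^2\cdot D$ on a compact divisor $D$. To leading order this radius is the mass of the lightest D4 brane, and the constant $\frac12\sigma$ is optimal for our estimate. The proof rests on a bound for Gopakumar--Vafa invariants that is uniform in the genus and the degree, which we derive from a cluster expansion of the topological vertex.
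\end{abstract}

\maketitle
\tableofcontents

\section{A divergent series in enumerative geometry}

\subsection{Introduction}
Curve counting on a Calabi--Yau threefold $X$ produces a formal series
\begin{equation}\label{eq.F}
F(u,t)=\sum_{g\ge2}F_g(t)\,u^{2g-2},\qquad
F_g(t)=\sum_{\beta}N_{g,\beta}\,e^{-t\cdot\beta},
\end{equation}
the free energy of the topological string. Here $N_{g,\beta}$ is the Gromov--Witten invariant of genus $g$ and class $\beta\in H_2(X,\Z)$, and $t\in H^2(X,\C)$. Physicists expect the divergence of $F$ to be governed by integers which count BPS states. These integers should appear in the singularities of the Borel transform
\begin{equation}\label{eq.borel}
\widehat F(\z,t)=\sum_{g\ge2}F_g(t)\,\frac{\z^{2g-3}}{(2g-3)!}.
\end{equation}
When $X$ is toric, we write $\widehat F$ as an explicit sum of double poles plus a function that is holomorphic in a large disc. This proves the prediction for the BPS states supported on curves and points. It also gives the Stokes jumps and the large genus asymptotics of $F$.

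\subsection{Gopakumar--Vafa invariants}
For $\beta\ne0$ put $F_\beta(u)=\sum_{g\ge0}N_{g,\beta}u^{2g-2}$. The \emph{Gopakumar--Vafa invariants} $n_{g,\beta}$ of \cite{GV} are defined by
\begin{equation}\label{eq.GV}
F_\beta(u)=\sum_{k\mid\beta}\frac1k\,\Phi_{\beta/k}(ku),\qquad
\Phi_\beta(u)=\sum_{g\ge0}n_{g,\beta}\Bigl(2\sin\frac u2\Bigr)^{2g-2}.
\end{equation}
We separate the genus zero term and write
\begin{equation}\label{eq.P}
\Phi_\beta(u)=n_{0,\beta}\Bigl(2\sin\frac u2\Bigr)^{-2}+P_\beta(u).
\end{equation}
For constant maps we use the standard value, in terms of Bernoulli numbers,
\begin{equation}\label{eq.const}
N_{g,0}=(-1)^g\,\frac{\chi(X)}2\,\frac{|B_{2g}B_{2g-2}|}{2g(2g-2)(2g-2)!}.
\end{equation}

\subsection{A conjecture on Stokes constants}
A \emph{D2--D0 charge} is a pair $\gamma=(\beta,m)$, where either $\beta\neq 0$ is effective and $m\in\Z$, or $\beta=0$ and $m$ is a positive integer. Its central charge and its multiplicity are
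$$
A_\gamma=2\pi(t\cdot\beta+2\pi i m),\qquad
\Omega(\gamma)=\begin{cases}n_{0,\beta}&\text{if }\beta\ne0,\\-\chi(X)&\text{if }\beta=0.\end{cases}
$$
The general conjecture identifies the singularities of $\widehat F$ with central charges of D-branes, and the Stokes constants with BPS indices; see \cite{GKKM,IM,DK} and the survey \cite{Gu}. Let $\w$ be a K\"ahler class, and let $t=T\w+iB$ with $B\in H^2(X,\R)$. For large $T$, branes wrapped on divisors or on $X$ have mass of order at least $T^2$. Below that scale the prediction, due to Gu, Kashani-Poor, Klemm and Mari\~no \cite{GKKM}, can be stated as follows.

\begin{conjecture}\label{conj}
There is $c>0$ such that, for large $T$, the odd function $\widehat F(\cdot,t)$ is meromorphic in $|\z|<cT^2$. Its poles are among the points $\pm\ell A_\gamma$, where $\gamma$ is a D2--D0 charge and $\ell\ge1$ is an integer. The principal part at $a=\ell A_\gamma$ is
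\begin{equation}\label{eq.principal}
\frac{S_a}{4\pi^2}\left(\frac a{(\z-a)^2}-\frac1{\z-a}\right),\qquad
S_a=\sum_{\ell'A_{\gamma'}=a}\frac{\Omega(\gamma')}{\ell'^{\,2}}.
\end{equation}
\end{conjecture}

The number $S_a$ is the \emph{Stokes constant} at $a$.

\subsection{Earlier work}
For the resolved conifold the Borel transform was computed by Pasquetti and Schiappa \cite{PS}, and analyzed rigorously by Alim, Saha, Teschner and Tulli \cite{ASTT}. That computation covers the toric threefolds without compact divisors. For these, $P_\beta=0$ and only finitely many $n_{0,\beta}$ are nonzero.

In the presence of a compact divisor, the factorial upper bounds of Borot, Eynard and Giacchetto \cite{BEG} for topological recursion concern the convergence of the Borel transform near the origin. They do not locate its singularities. For local $\mathbb P^2$, Conjecture \ref{conj} has strong numerical support \cite{CESV,DK}. We know of no published proof for any toric threefold with a compact divisor.

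The argument of \cite{GKKM} keeps the first term of \eqref{eq.P} and neglects $P_\beta$. For a fixed class this is harmless, since $P_\beta$ is entire. But the classes that matter for $F_g(t)$ have degree proportional to $g$. One therefore needs a bound on $P_\beta$ that is uniform in $\beta$, and this is what we supply.

\section{Conjecture \ref{conj} for toric threefolds}

\subsection{The setting}
From now on $X$ is a smooth semi-projective toric Calabi--Yau threefold. Its fan is the cone over a regular unimodular triangulation of a convex lattice polygon. The $N_{g,\beta}$ are defined by localization with respect to the two-dimensional torus that preserves the volume form. They are rational numbers. We assume that $X$ has a compact divisor, fix a K\"ahler class $\w$, and put
$$
\sigma=\min\{\w^2\cdot D\mid D\text{ is a compact toric prime divisor of }X\}.
$$
We denote the compact torus-invariant curves by $C_e$ and call them \emph{edges}. Every effective class is a sum of edges. The \emph{degree} of $\beta$ is $d=\w\cdot\beta$. After rescaling $\w$, which leaves $\sigma T^2$ unchanged, we assume that every edge has degree at least $1$. The letter $C$ denotes constants $\ge1$ that depend only on $(X,\w)$ and may change from line to line.

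\subsection{Statement of the results}
Let
$$
\rho(\z,a)=\frac{\z(3a^2-\z^2)}{(a^2-\z^2)^2}.
$$

\begin{theorem}\label{thm.main}
There are constants $T_0,C_1$ such that the following holds for all $T\ge T_0$ and all $B\in H^2(X,\R)$, with $t=T\w+iB$.

{\rm(a)} Each $F_g(t)$, $g\ge2$, converges absolutely. The series $\widehat F(\z,t)$ converges near $\z=0$ and extends meromorphically to the disc
$$
|\z|<R(T):=\tfrac12\sigma T^2-C_1T\log T.
$$

{\rm(b)} In this disc,
\begin{equation}\label{eq.main}
\widehat F(\z,t)=\frac1{2\pi^2}\sum_\beta\Biggl(\sum_{\gamma=(\beta,m)}\ \sum_{\ell\ge1}\frac{\Omega(\gamma)}{\ell^2}\,\rho(\z,\ell A_\gamma)\Biggr)+H(\z,t).
\end{equation}
The sum, taken in the indicated order, is meromorphic on $\C$. The function $H$ is holomorphic in the disc and satisfies $|H|\le e^{C_1T}$.

{\rm(c)} Conjecture \ref{conj} holds for $X$, with any $c<\sigma/2$.
\end{theorem}

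For fixed $B$ and $\gamma$ we have $A_\gamma=O(T)$, so every charge enters the disc when $T$ is large. For example, let $X$ be local $\mathbb P^2$ and $\w$ the hyperplane class, so that $\sigma=1$. For coprime $d,m$, the Stokes constants at $2\pi(dt+2\pi im)$ are $3,-6,27,-192,\dots$ for $d=1,2,3,4,\dots$.

A D4 brane on $D$ has mass asymptotic to $\frac12T^2\w^2\cdot D$. So the disc reaches, to leading order, the place where the next singularities are expected. They were observed numerically for local $\mathbb P^2$ in \cite{DK}. Accordingly, our estimate fails on larger discs.

\begin{theorem}\label{thm.sharp}
Let $\theta>\sigma/2$. There is no constant $C_2$ such that, for all large $T$ and all $B$, the function $H$ extends holomorphically to $|\z|<\theta T^2$ with $|H|\le e^{C_2T}$.
\end{theorem}

The main work goes into the following estimate.

\begin{theorem}\label{thm.GV}
For every effective class $\beta\ne0$ of degree $d$:

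{\rm(a)} $n_{g,\beta}=0$ for $g>d^2/(2\sigma)+Cd$.

{\rm(b)} $|n_{0,\beta}|\le C^d$, and for all $u\in\C$,
\begin{equation}\label{eq.Pbound}
|P_\beta(u)|\le(2+d|u|)^{Cd}\exp\left(\Bigl(\frac{d^2}{2\sigma}+Cd\Bigr)|\im u|\right).
\end{equation}

{\rm(c)} $|n_{g,\beta}|\le C^{d+g}(d^2/g)^{2g}$ for all $g\ge1$.
\end{theorem}

\subsection{Plan of the proof}
In Section \ref{sec.borel} we deduce Theorem \ref{thm.main} from Theorem \ref{thm.GV}. Section \ref{sec.known} collects the results that we quote. In Section \ref{sec.cluster} we bound $F_\beta$ on the lines $\im u=\pm1/d$. In Section \ref{sec.genus} we bound its growth as $\im u\to\infty$, and the maximum principle then gives Theorem \ref{thm.GV}. Theorem \ref{thm.sharp} is proved at the end of that section. Section \ref{sec.asym} treats large genus asymptotics and Stokes jumps.

\subsection{Extensions and limits}
Section \ref{sec.borel} uses no toric geometry. It reduces Conjecture \ref{conj} for a projective Calabi--Yau threefold to Theorem \ref{thm.GV}(b) with some $\sigma>0$. We do not prove that estimate in the projective case. Nor do we determine the singularities that carry D4 charge.

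\section{The Borel transform of $F$}\label{sec.borel}

Here we prove Theorem \ref{thm.main}, assuming Theorem \ref{thm.GV}. Let $\B$ be the linear map with $\B(u^n)=\z^{n-1}/(n-1)!$ for $n\ge1$ and $\B(u^n)=0$ for $n\le0$. By \eqref{eq.GV}, the nonzero classes contribute to $\widehat F$ the sum
\begin{equation}\label{eq.termwise}
\sum_{\beta\ne0}\sum_{k\ge1}\frac{e^{-kt\cdot\beta}}k\,\B\bigl(\Phi_\beta(ku)\bigr).
\end{equation}
We split each term according to \eqref{eq.P}. The estimates \eqref{eq.est0} and \eqref{eq.est1} below show that the suprema of the terms on $|\z|\le1$ are summable for large $T$. By Cauchy's inequalities, each $F_g(t)$ then converges absolutely, and the termwise transform \eqref{eq.termwise} is justified. We use throughout that the number of effective classes of degree at most $d$ grows polynomially in $d$.

\subsection{The genus zero terms}
This is the computation of \cite{PS,GKKM}, with attention to convergence. Since $(2\sin\frac u2)^{-2}=\sum_{\ell\in\Z}(u-2\pi\ell)^{-2}$, the coefficient of $u^{2g-2}$ in this function is, for $g\geq 2$,
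$$
c_g=2(2g-1)\sum_{\ell\ge1}(2\pi\ell)^{-2g}\in(0,1).
$$
Hence the genus zero part of the $(\beta,k)$ term of \eqref{eq.termwise} satisfies
\begin{equation}\label{eq.est0}
\Biggl|n_{0,\beta}\,e^{-kt\cdot\beta}\sum_{g\ge2}c_g\frac{(k\z)^{2g-3}}{(2g-3)!}\Biggr|\le C^de^{k(|\z|-Td)}.
\end{equation}
For $\re x>0$ and $g\ge2$, the Lipschitz summation formula reads
$$
\sum_{k\ge1}k^{2g-3}e^{-kx}=(2g-3)!\sum_{m\in\Z}(x+2\pi im)^{2-2g}.
$$
Moreover,
\begin{equation}\label{eq.rho}
\rho(\z,a)=\sum_{g\ge2}(2g-1)\,a^{2-2g}\z^{2g-3}\qquad(|\z|<|a|).
\end{equation}
It follows that, for fixed $\beta$ and small $\z$, the genus zero parts sum over $k$ to
\begin{equation}\label{eq.oneclass}
\frac{n_{0,\beta}}{2\pi^2}\sum_{m\in\Z}\sum_{\ell\ge1}\ell^{-2}\rho(\z,\ell A_{(\beta,m)}).
\end{equation}
Since $\rho(\z,a)=O(|a|^{-2})$ as $a\to\infty$, locally uniformly in $\z$, this sum is meromorphic on $\C$. Likewise, Euler's formula $|B_{2g}|=2(2g)!\sum_{\ell\geq 1}(2\pi\ell)^{-2g}$ turns \eqref{eq.const} into the $\beta=0$ term of \eqref{eq.main}.

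Fix any $R>0$. All but finitely many classes satisfy $Td\ge R+1$. For those, \eqref{eq.est0} shows that \eqref{eq.oneclass} is holomorphic on $|\z|\le R$ and bounded there by $2C^de^{R-Td}$. These bounds are summable once $e^T>C$. Thus the sum in \eqref{eq.main} is meromorphic on $\C$, and its principal parts can be read off term by term. The principal part of $\rho(\z,a)$ at $\z=a$ is
$$
\frac12\left(\frac a{(\z-a)^2}-\frac1{\z-a}\right),
$$
which gives \eqref{eq.principal}.

\subsection{The higher genus terms}
Define
\begin{equation}\label{eq.H}
H(\z,t)=\sum_{\beta\ne0}\sum_{k\ge1}\frac{e^{-kt\cdot\beta}}k\,\B\bigl(P_\beta(ku)\bigr).
\end{equation}
We write the Borel transform as the contour integral of a Hadamard product, a classical device that is used for instance in \cite{CG}. For an entire function $f$ and any $r>0$,
$$
(\B f)(\z)=\frac1{2\pi i}\oint_{|u|=r}f(u)\,e^{\z/u}\,\frac{du}{u^2}.
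$$
Take $f(u)=P_\beta(ku)$ and $r=\sigma T/(kd)$. On the contour, \eqref{eq.Pbound} gives
$$
|P_\beta(ku)|\le(2+\sigma T)^{Cd}\,e^{dT/2+C\sigma T}.
$$
For $|\z|\le R(T)$ we also have $|e^{\z/u}|\le e^{kdT/2}\,T^{-C_1kd/\sigma}$. Since $|e^{-kt\cdot\beta}|=e^{-kdT}$, the $(\beta,k)$ term of \eqref{eq.H} is at most
\begin{equation}\label{eq.est1}
\frac d{\sigma T}\,e^{C\sigma T}\Bigl((2+\sigma T)^C\,T^{-C_1/\sigma}\Bigr)^{kd}.
\end{equation}
Choose $C_1>C\sigma$. For large $T$ the bracket is at most $1/2$. So \eqref{eq.H} converges uniformly on the disc, and $|H|\le e^{C_1T}$. This proves Theorem \ref{thm.main}. \qed

\section{Formulas from the theory of the topological vertex}\label{sec.known}

Put $q=e^{iu}$ and $[k]=2i\sin(ku/2)$, and let
$$
Z=\exp\Bigl(\sum_{\beta\ne0}F_\beta\,Q^\beta\Bigr)=\sum_\beta Z_\beta\,Q^\beta.
$$

\subsection{Finiteness}
For each $\beta$, the $n_{g,\beta}$ are integers and vanish for large $g$. This is due to Konishi \cite{K}, after Peng \cite{P}. Hence $P_\beta$ is an even trigonometric polynomial. Also $F_\beta$ and $Z_\beta$ are rational functions of $q$, regular when $u\notin\R$.

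\subsection{The vertex formula}
For a partition $\lambda$, let $\lambda^t$ be its transpose and let $\kappa(\lambda)=\sum_i\lambda_i(\lambda_i-2i+1)=-\kappa(\lambda^t)$. Let $\xi_\mu$ be the specialization of symmetric functions with power sums
$$
p_k(\xi_\mu)=\frac1{[k]}+\sum_i\bigl(q^{k(\mu_i-i+1/2)}-q^{k(-i+1/2)}\bigr).
$$
In terms of skew Schur functions, put
$$
V_{\lambda\mu\nu}=s_\mu(\xi_\emptyset)\sum_\eta s_{\lambda/\eta}(\xi_{\mu^t})\,s_{\nu/\eta}(\xi_\mu).
$$
The topological vertex is $q^{\kappa(\nu)/2}V_{\lambda\mu\nu^t}$. The gluing formula of \cite{AKMV} was proved in \cite{LLLZ,MOOP}; see \cite[Sec.~2]{K} for these conventions. After absorbing the factors $q^{\kappa(\nu)/2}$ into the edges, it reads
\begin{equation}\label{eq.vertex}
Z=\sum_{(\lambda_e)}\ \prod_e\bigl(\epsilon_eQ^{C_e}\bigr)^{|\lambda_e|}q^{f_e\kappa(\lambda_e)/2}\prod_{\text{fixed points}}V_{\lambda\mu\nu}.
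\end{equation}
The sum is over assignments of a partition to each edge. Each slot of $V$ holds $\lambda_e$ or $\lambda_e^t$ for the corresponding edge $e$, or $\emptyset$ if the corresponding invariant curve is not compact. The signs $\epsilon_e$, the integers $f_e$ and the pattern of transposes do not depend on $(\lambda_e)$. Their values will play no role.

\subsection{Box counting}
The Gromov--Witten/Donaldson--Thomas correspondence for toric threefolds, together with localization \cite[Sec.~4]{MNOP}, \cite{MOOP}, gives the following identity of Laurent expansions at $q=0$:
\begin{equation}\label{eq.DT}
Z\cdot\prod_{n\ge1}(1-q^n)^{-n\chi(X)}=\sum_Y(-1)^{\sum_em_e|\lambda_e|}\,q^{\chi(\cO_Y)}Q^{[Y]}.
\end{equation}
Here $Y$ runs over the compact subschemes of dimension at most $1$ that are invariant under the full torus. The normal bundle of $C_e$ is $\cO(m_e)\oplus\cO(-2-m_e)$, and the partition $\lambda_e$ describes the thickening of $Y$ along $C_e$.

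Write $C_e=D\cap D'$ with $D,D'$ toric prime divisors. A box $b\in\lambda_e$ is a monomial in the local equations of $D$ and $D'$, with exponents $x_D(b),x_{D'}(b)\ge0$. At a fixed point $\alpha$, the scheme $Y$ is given by a set of monomials $\pi_\alpha\subset\Z_{\ge0}^3$. It is the union of a finite set and of the cylinders over the adjacent partitions. Let $|\pi_\alpha|$ be the sum over $\pi_\alpha$ of $1$ minus the number of cylinders containing the point. By \cite[Sec.~4]{MNOP},
\begin{equation}\label{eq.chi}
\chi(\cO_Y)=\sum_\alpha|\pi_\alpha|+\sum_e\sum_{b\in\lambda_e}\bigl(1-x_D(b)\,D\cdot C_e-x_{D'}(b)\,D'\cdot C_e\bigr).
\end{equation}

\subsection{Operators on symmetric functions}
We use the operators $\E_a(z)$ of Okounkov and Pandharipande \cite[Sec.~2]{OP1}, \cite[Sec.~2]{OP2}. For $v=(a,b)\in\Z^2\setminus\{0\}$ put $\E_v=\E_a(ibu)$. This operator lowers the degree of a symmetric function by $a$, and
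\begin{equation}\label{eq.comm}
\E_v\E_w-\E_w\E_v=\begin{cases}[\det(v,w)]\,\E_{v+w}&\text{if }v+w\ne0,\\ a&\text{if }v+w=0.\end{cases}
\end{equation}
For $k\ge1$, the operator $\E_{(-k,0)}$ is multiplication by $p_k$, and $\E_{(k,0)}=k\,\partial/\partial p_k$. Furthermore,
\begin{equation}\label{eq.eigen}
\E_{(0,k)}s_\mu=p_k(\xi_\mu)s_\mu,\qquad
\E_{(0,-k)}s_\mu=-p_k(\xi_{\mu^t})s_\mu,\qquad
q^{f\kappa/2}\E_{(-k,0)}q^{-f\kappa/2}=\E_{(-k,fk)},
\end{equation}
where $\kappa$ acts on $s_\mu$ by $\kappa(\mu)$. For an operator $U$, we write $\la U\ra$ for the constant term of $U(1)$.

\section{A cluster expansion for the free energy}\label{sec.cluster}

The goal of this section is the following bound.

\begin{proposition}\label{prop.line}
If $\beta\ne0$ is effective of degree $d$ and $|\im u|=1/d$, then $|F_\beta(u)|\le(Cd|u|)^{8d}$.
\end{proposition}

When $|u|$ is of order $1/d$, this bound is exponential in $d$, while $Z_\beta$ can be factorially large. So the cancellations in $\log Z$ must be carried out before we take absolute values.

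\subsection{Connected correlators}
Let $\varepsilon_1,\dots,\varepsilon_n$ be commuting variables with $\varepsilon_j^2=0$. The \emph{connected correlator} $\la U_1,\dots,U_n\ra^\circ$ is the coefficient of $\varepsilon_1\cdots\varepsilon_n$ in
$$
\log\bigl\la(1+\varepsilon_1U_1)\cdots(1+\varepsilon_nU_n)\bigr\ra.
$$
It is multilinear and has two further properties.
\begin{itemize}
\item[(P1)] $\la\dots,U,U',\dots\ra^\circ-\la\dots,U',U,\dots\ra^\circ=\la\dots,UU'-U'U,\dots\ra^\circ$.
\item[(P2)] For $n\ge2$ it vanishes if some $U_j$ is a scalar, if $U_n(1)$ is a constant, or if $U_1$ raises degrees.
\end{itemize}
Property (P1) holds because exchanging the factors $1+\varepsilon U$ and $1+\varepsilon'U'$ changes their product by $\varepsilon\varepsilon'(UU'-U'U)$. In each case of (P2), one factor comes out of the bracket as a scalar.

Konishi \cite{K} used expansions of such correlators in commutators to prove finiteness. We need a quantitative version. It takes the form of the tree bounds of statistical mechanics \cite{Br}.

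\begin{lemma}\label{lem.tree}
Let $y=|\im u|>0$. Let $v_1,\dots,v_n\in\Z^2\setminus\{0\}$ have Euclidean norms $|v_j|\le s_j$, and put $s=\sum_js_j$. Then
\begin{equation}\label{eq.tree}
|\la\E_{v_1},\dots,\E_{v_n}\ra^\circ|\le\frac{(2|u|)^{n-1}}y\,s_1\cdots s_n\,s^{n-2}\exp\Bigl(\frac y2\sum_{i<j}s_is_j\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
For every integer $k$,
\begin{equation}\label{eq.sin}
|k|y\le|[k]|\le|k|\,|u|\,e^{|k|y/2}.
\end{equation}
We use induction on $n$. For $n=1$ and $v_1=(a,b)$, the correlator is $1/[b]$ if $a=0$, and $0$ otherwise. So \eqref{eq.tree} follows from \eqref{eq.sin}.

Let $n\ge2$ and let $M$ be the right side of \eqref{eq.tree}. Choose $i$ with $s_i$ minimal. Using (P1), move $\E_{v_i}$ to the right end if the first coordinate of $v_i$ is nonnegative, and to the left end otherwise. The final correlator vanishes by (P2). What remains is at most one commutator term for each $j\ne i$.

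Suppose that $v_i+v_j=0$. Then the commutator is a scalar, and its term vanishes for $n\ge3$. For $n=2$ it is the only term, and it has modulus at most $s_i\le M$, because $|u|\ge y$ and $s_j\geq 1$.

Suppose that $v_i+v_j\ne0$. Then the term is $\pm[\det(v_i,v_j)]$ times a correlator of $n-1$ operators, in which we give $v_i+v_j$ the weight $s_i+s_j$. This merger leaves $s$ unchanged and lowers the sum over pairs in \eqref{eq.tree} by $s_is_j$. We have $|\det(v_i,v_j)|\le s_is_j$. By \eqref{eq.sin} and the induction hypothesis, the term is at most $M(s_i+s_j)/(2s)$.

Finally, $\sum_{j\ne i}(s_i+s_j)=s+(n-2)s_i\le2s$ by the choice of $i$.
\end{proof}

\subsection{The free energy as a sum over connected graphs}
Let $\mathbf x,\mathbf y,\mathbf z,\mathbf w$ be alphabets, with power sums $x_k,y_k,z_k,w_k$. The skew Cauchy identity and \eqref{eq.eigen} show that $\sum V_{\lambda\mu\nu}s_\lambda(\mathbf x)s_\mu(\mathbf y)s_\nu(\mathbf z)$ is the value at $w_k=1/[k]$ of
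\begin{equation}\label{eq.block1}
e^{\sum x_kz_k/k}\,\Bigl\la e^{\sum w_k\E_{(k,0)}/k}\ e^{\sum(z_k\E_{(0,k)}-x_k\E_{(0,-k)})/k}\ e^{\sum y_k\E_{(-k,0)}/k}\Bigr\ra.
\end{equation}
All sums here are over $k\ge1$. Setting $w_k=1/[k]$ is the same as taking the Hall inner product, in the alphabet $\mathbf w$, with
\begin{equation}\label{eq.block2}
e^{\sum w_k/(k[k])}=\bigl\la e^{\sum w_k\E_{(0,k)}/k}\bigr\ra.
\end{equation}
For an edge, \eqref{eq.eigen} gives
\begin{equation}\label{eq.block3}
\sum_\lambda Q^{|\lambda|C_e}q^{f_e\kappa(\lambda)/2}s_\lambda(\mathbf x)s_\lambda(\mathbf y)=\Bigl\la e^{\sum x_k\E_{(k,0)}/k}\ e^{\sum Q^{kC_e}y_k\E_{(-k,f_ek)}/k}\Bigr\ra.
\end{equation}
Transposing $\lambda$ in one of the Schur functions, or inserting $\epsilon_e^{|\lambda|}$, only changes the signs of some power sums.

We call the series \eqref{eq.block1}--\eqref{eq.block3} \emph{blocks}, and their alphabets \emph{ports}. Take one block \eqref{eq.block1} and one block \eqref{eq.block2} for each fixed point. Take one block \eqref{eq.block3}, with the appropriate signs, for each edge. Set to zero the ports of non-compact curves. The remaining ports come in pairs. Since Schur functions are orthonormal, \eqref{eq.vertex} says that $Z$ is obtained from the product of all blocks by taking the Hall inner product along each pair of ports.

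A \emph{label} is a pair $a=(\text{port},k)$, and $p_a$ denotes the corresponding power sum. Write the logarithm of a block as
$$
\sum_{n\ge1}\frac1{n!}\sum_{a_1,\dots,a_n}W(a_1,\dots,a_n)\prod_{j=1}^n\frac{p_{a_j}}{k_j},
$$
with $W$ symmetric. The operators inside any one exponential of \eqref{eq.block1}--\eqref{eq.block3} commute. Hence, up to a sign and a power of $Q$, the coefficient $W(a_1,\dots,a_n)$ is a connected correlator of operators $\E_{v_1},\dots,\E_{v_n}$ in some order. They satisfy $|v_j|\le c\,k_j$, where $c=1+\max_e|f_e|$. The only exception is an additional term $1$, for $n=2$, from the prefactor in \eqref{eq.block1}.

The Hall inner product of $p_{k_1}\cdots p_{k_n}$ with another monomial is a sum over the bijections between their factors that preserve the indices. Each bijection has weight $\prod k_j$. So $Z$ is a sum over graphs, as in Wick's theorem. The weights are multiplicative over connected components. By the exponential formula,
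\begin{equation}\label{eq.graphs}
\log Z=\sum_{r\ge1}\frac1{r!}\sum_{n_1,\dots,n_r\ge1}\frac1{n_1!\cdots n_r!}\sum_{\text{blocks, labels}}\ \sum_{\text{matchings}}\ \prod_{\text{nodes}}W\prod_{\text{links}}\frac1k.
\end{equation}
Here there are $r$ numbered \emph{nodes}. Node $i$ is assigned a block and has $n_i$ numbered legs, each with a label of that block. The last sum is over the perfect matchings of the legs that give a connected graph, and in which each \emph{link} joins legs with paired ports and the same $k$.

\subsection{Proof of Proposition \ref{prop.line}}
Consider a nonzero term of \eqref{eq.graphs} that contributes to $Q^\beta$. At each node, the operators must have total degree zero. So the sums of the $k$'s at the two ports of the block of an edge $e$ are equal. Call their common value $d_e$. Then $\beta=\sum d_eC_e$, and thus $\sum d_e\le d$. For the same reason, the sum of the $k$'s at the port $\mathbf w$ of a block \eqref{eq.block1} equals the sum at its port $\mathbf y$. Therefore the sum of $k$ over all links is at most $4d$, and
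\begin{equation}\label{eq.size}
\sum_{\text{legs}}k\le8d.
\end{equation}

Put $K=d|u|\ge1$. At a node with $n$ legs, apply Lemma \ref{lem.tree} with $y=1/d$ and $s_j=ck_j$. By \eqref{eq.size} we have $s\le8cd$, so the exponential in \eqref{eq.tree} is at most $e^{2cs}$. Also $s_1\cdots s_n\le e^s$ and $s^{n-2}\le n!\,e^s$. Omitting the power of $Q$, we get
\begin{equation}\label{eq.W}
|W(a_1,\dots,a_n)|\le n!\,d^{2-n}(CK)^{k_1+\dots+k_n}.
\end{equation}
This also covers the exceptional term with $n=2$.

Let $N=\sum n_i\le8d$ be the number of legs, and let $h=N/2-r+1\ge0$ be the first Betti number of the graph. By \eqref{eq.size} and \eqref{eq.W},
$$
\frac1{n_1!\cdots n_r!}\prod_{\text{nodes}}|W|\le(CK)^{8d}\,d^{2r-N}=(CK)^{8d}\,d^{2-2h}.
$$

A connected matching consists of a spanning tree and $h$ further links. By Cayley's formula, the number of choices for the tree, together with the legs that it uses, is at most
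$$
\sum_{\text{trees on }\{1,\dots,r\}}\ \prod_{\{i,j\}\in\text{tree}}n_in_j=n_1\cdots n_r\,N^{r-2}\le2^NN^r.
$$
The remaining $2h$ legs can be matched in at most $N^h$ ways. Moreover $N^r/r!\le e^N$. So for fixed $r$, $n_i$, blocks and labels, the total contribution to \eqref{eq.graphs} is at most
$$
(CK)^{8d}\,(2e)^N\,d^2\,(N/d^2)^h\le(CK)^{8d}\,(2e)^{8d}\,d^2\,8^{4d}.
$$
The $n_i$ form a composition of an integer at most $8d$, and so do the $k$'s of the legs. There are boundedly many blocks and ports. Hence there are at most $C^d$ choices of $r$, $n_i$, blocks and labels. The proposition follows. \qed

\section{A genus bound and its consequences}\label{sec.genus}

\subsection{The Euler characteristic of an invariant curve}

\begin{lemma}\label{lem.chi}
Every subscheme $Y$ of degree $d$ in \eqref{eq.DT} satisfies $\chi(\cO_Y)\ge-d^2/(2\sigma)-Cd$.
\end{lemma}

\begin{proof}
For a box $b\in\lambda_e$ write $C_b=C_e$. There are at most $d$ boxes. For a toric prime divisor $D$ and $i\ge0$, the \emph{layer} $(D,i)$ is the set of boxes $b$, on edges contained in $D$, with $x_D(b)=i$. Each box lies in exactly two layers, and these two layers determine it. So two distinct boxes share at most one layer. Let $L_{D,i}=\sum_{b\in(D,i)}C_b$, a divisor on the surface $D$. We write $(\ \cdot\ )_D$ for the intersection product on $D$.

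Let $C_e=D\cap D'$. Then $D'\cdot C_e=(C_e^2)_D$. Also $\sum_{b\in\lambda_e}x_{D'}(b)$ is the number of unordered pairs of distinct boxes of $\lambda_e$ that share a layer of $D$. The same holds with $D$ and $D'$ exchanged.

Next, $|\pi_\alpha|$ is at least minus the sum of the sizes of the pairwise intersections of the cylinders. Suppose that $C_e$ and $C_{e'}$ meet at $\alpha$ and lie in $D$. Then $(C_e\cdot C_{e'})_D=1$. The points common to their cylinders correspond bijectively to the pairs $(b,b')\in\lambda_e\times\lambda_{e'}$ with $x_D(b)=x_D(b')$. Thus \eqref{eq.chi} gives
$$
\chi(\cO_Y)\ge-\sum_{(D,i)}\ \sum_{\substack{\{b,b'\}\subset(D,i)\\ b\ne b'}}(C_b\cdot C_{b'})_D\ge-\frac12\sum_{(D,i)}(L_{D,i}^2)_D-Cd.
$$

If $D$ is compact, the Hodge index theorem gives $(L_{D,i}^2)_D\le(\w\cdot L_{D,i})^2/\sigma$. If $D$ is not compact, it is projective over an affine variety of positive dimension. Its compact curves lie in fibers, so their intersection form is negative semidefinite, and the same inequality holds. Finally, since distinct boxes share at most one layer,
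$$
\sum_{(D,i)}(\w\cdot L_{D,i})^2\le d^2+\sum_b(\w\cdot C_b)^2\le d^2+Cd.
$$
The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm.GV}}
Let $G(d)=d^2/(2\sigma)+Cd$. By \eqref{eq.DT} and Lemma \ref{lem.chi}, we have $Z_\beta=O(|q|^{-G(d)})$ as $q\to0$. Since $G(d)+G(d')\le G(d+d')$, the same bound holds for the coefficient $F_\beta$ of $\log Z$. M\"obius inversion of \eqref{eq.GV} gives
\begin{equation}\label{eq.mobius}
\Phi_\beta(u)=\sum_{k\mid\beta}\frac{\mu(k)}k\,F_{\beta/k}(ku).
\end{equation}
Only effective classes $\beta/k$ contribute, so $k\le d$. As $kG(d/k)\le G(d)$, we get $\Phi_\beta=O(|q|^{-G(d)})$. Hence $n_{g,\beta}=0$ for $g-1>G(d)$. This proves (a).

Enlarge $C$ so that $n_{g,\beta}=0$ for $g>G$, where $G=G(d)$. If $\im u=-1/d$, then Proposition \ref{prop.line} applies to every term of \eqref{eq.mobius}, because $\beta/k$ has degree $d/k$ and $\im(ku)=-k/d$. With $N=\lceil8d\rceil$, we obtain
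\begin{equation}\label{eq.line}
|\Phi_\beta(u)|\le(Cd|u|)^N\qquad(\im u=-1/d).
\end{equation}

Let $f$ be an even trigonometric polynomial of degree at most $G$ that satisfies a bound of the form \eqref{eq.line}. The function
$$
f(u)\,e^{iGu}\,(du+2i)^{-N}
$$
is holomorphic on the half-plane $\im u\ge-1/d$ and tends to $0$ at infinity there. On the boundary line, $|du+2i|=d|u|$ and $|e^{iGu}|=e^{G/d}\le C^d$. By the maximum principle, the function is bounded by $C^d$ on the half-plane. Since $f$ is even,
\begin{equation}\label{eq.PL}
|f(u)|\le C^d(2+d|u|)^Ne^{G|\im u|}\qquad(u\in\C).
\end{equation}

On the line $\im u=-1/d$ we have $1/d\le|2\sin\frac u2|\le3$. So \eqref{eq.PL} applies to $f=(2\sin\frac u2)^2\Phi_\beta$. At $u=0$ it gives $|n_{0,\beta}|\le C^d$. By \eqref{eq.P}, the polynomial $P_\beta$ therefore satisfies a bound of the form \eqref{eq.line} as well. Applying \eqref{eq.PL} to $f=P_\beta$ proves (b).

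For (c), note that every $x\in\C$ equals $2\sin\frac u2$ for some $u$ with $|u|\le C|x|$. So \eqref{eq.PL} for $f=(2\sin\frac u2)^2\Phi_\beta$ gives
$$
\Bigl|\sum_gn_{g,\beta}x^{2g}\Bigr|\le C^de^{Cd^2|x|}.
$$
Now apply Cauchy's inequality on the circle $|x|=g/d^2$. \qed

\subsection{Proof of Theorem \ref{thm.sharp}}
Suppose that $C_2$ exists; we may take it positive. Write
$$
\widetilde P_\beta(u)=\sum_{k\mid\beta}\frac1kP_{\beta/k}(ku)=\sum_{n\ge0}a_{n,\beta}u^n.
$$
The coefficient of $\z^{n-1}$ in $H$ is $\sum_\beta a_{n,\beta}e^{-t\cdot\beta}/(n-1)!$, an absolutely convergent Fourier series in $B$. Cauchy's inequality in $\z$ and Fourier inversion in $B$ give
$$
|a_{n,\beta}|\le(n-1)!\,e^{(d+C_2)T}(\theta T^2)^{1-n}
$$
for $n\ge1$ and all large $T$. Fix $\beta$, take $T=2n/(d+C_2)$, and let $n\to\infty$. By Stirling's formula,
$$
\limsup_{n\to\infty}\,(n!\,|a_{n,\beta}|)^{1/n}\le\frac{(d+C_2)^2}{4\theta}.
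$$
The left side is the exponential type of the trigonometric polynomial $\widetilde P_\beta$, which is its degree. Also $F_\beta-\widetilde P_\beta=O(q)$ as $q\to0$. Hence $F_\beta$ has order at least $-d^2/(4\theta)-C'd$ at $q=0$, with $C'$ independent of $\beta$. Exponentiating, we get the same bound for $Z_\beta$.

We claim that the sign in \eqref{eq.DT} depends only on the class $[Y]$. Let $(i_D,j_D,1)$ be the generator of the ray of $D$, and put $\Delta=\sum_Di_Dj_D\,D$. It suffices to show that $\Delta\cdot C_e\equiv m_e\pmod2$. The edge $e$ corresponds to a segment $pp'$ of the triangulation, shared by triangles $pp'p_1$ and $pp'p_2$. The coefficients in the relation
$$
p_1+p_2+m_e\,p-(2+m_e)\,p'=0
$$
are the intersection numbers of $C_e$ with the four corresponding divisors. The other toric divisors do not meet $C_e$. If $m_e$ is even, then $p_1\equiv p_2\pmod 2$, and $\Delta\cdot C_e$ is even. If $m_e$ is odd, then by unimodularity the four points represent all four classes of $(\Z/2)^2$, and $\Delta\cdot C_e$ is odd. This proves the claim.

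So there is no cancellation in \eqref{eq.DT}. Consequently every $Y$ of degree $d$ satisfies
\begin{equation}\label{eq.false}
\chi(\cO_Y)\ge-\frac{d^2}{4\theta}-C'd.
\end{equation}
Choose a compact $D$ with $\w^2\cdot D=\sigma$. Write the ample class $\w|_D$ as $\sum_{C_e\subset D}b_eC_e$ with real $b_e\ge0$. Let $Y\subset D$ be the divisor $\sum\lfloor jb_e\rfloor C_e$, where $j\to\infty$. Its degree is $d=j\sigma+O(1)$. By adjunction,
$$
\chi(\cO_Y)=-\tfrac12\bigl(Y\cdot(Y+K_D)\bigr)_D=-\frac{d^2}{2\sigma}+O(d).
$$
This contradicts \eqref{eq.false}, since $4\theta>2\sigma$. \qed

\section{Large genus asymptotics and Stokes jumps}\label{sec.asym}

Fix $t$ as in Theorem \ref{thm.main}, and $0<R<R(T)$ such that no point $\ell A_\gamma$ lies on the circle $|\z|=R$. Let $\mathcal A$ be the finite set of points $\ell A_\gamma$ inside this circle. For a direction $\phi\in(-\pi/2,\pi/2]$, define the truncated lateral Borel sums
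$$
\mathcal S^\pm_\phi(u)=\int_0^{Re^{i\phi}}e^{-\z/u}\,\widehat F(\z,t)\,d\z.
$$
The path is the segment, with small detours to the left ($+$) or to the right ($-$) of the poles on it.

\begin{theorem}\label{thm.asym}
{\rm(a)} As $g\to\infty$,
$$
F_g(t)=\frac{(2g-1)(2g-3)!}{2\pi^2}\sum_{a\in\mathcal A}\frac{S_a}{a^{2g-2}}+O\left(\frac{(2g-3)!}{R^{2g}}\right).
$$

{\rm(b)} For every $\varepsilon>0$, both $\mathcal S^\pm_\phi(u)$ are asymptotic to $F(u,t)$ as $u\to0$ in the sector $|\arg u-\phi|\le\pi/2-\varepsilon$. Moreover,
$$
\mathcal S^+_\phi(u)-\mathcal S^-_\phi(u)=\frac i{2\pi}\sum_{a\in\mathcal A,\ \arg a=\phi}S_a\Bigl(1+\frac au\Bigr)e^{-a/u}.
$$
\end{theorem}

\begin{proof}
By Theorem \ref{thm.main}, the function $\widehat F-\frac1{2\pi^2}\sum_{a\in\mathcal A}S_a\,\rho(\z,a)$ is holomorphic on a neighborhood of $|\z|\le R$. Cauchy's inequality and \eqref{eq.rho} give (a).

The first statement of (b) is Watson's lemma. For the second, \eqref{eq.principal} shows that the residue of $e^{-\z/u}\widehat F$ at $a$ is $-\frac{S_a}{4\pi^2}(1+a/u)e^{-a/u}$. The difference of the two paths encircles each pole on the segment once, clockwise.
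\end{proof}

\end{document}
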